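# Quasiconformal classification of Basilica and cactus Julia sets, and the limits of universality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two Basilica Julia sets of geometrically finite rational maps are quasiconformally equivalent if and only if they are related by a type-preserving homeomorphism. This proves the Basilica universality conjecture of Luo, Mj and Mukherjee for rational maps. The theorem holds for a larger class of Julia sets, which we call cacti. We also disprove their universality conjecture in conformal dimension one and their David hierarchy conjecture.

## 1. Introduction

Homeomorphisms of the sphere are assumed to preserve orientation. The other case follows by complex conjugation.

A rational map is *geometrically finite* if every critical point in its Julia set $J$ has a finite orbit. Suppose that $J$ is connected and that some Fatou component $\Omega$ is completely invariant. We call the other Fatou components *bubbles*. We call $J$ a *cactus* if there are at least two bubbles, and any two are joined by a finite chain of bubbles in which consecutive closures meet.

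A *Basilica* is an image of $J(z^2-1)$ under a homeomorphism of the sphere. Every geometrically finite Basilica Julia set is a cactus. Indeed, its non-Jordan Fatou component is the only one whose boundary has interior in $J$, so it is completely invariant. Rabbits are also cacti.

A prime end of a Fatou component is *parabolic* if it eventually maps to a parabolic periodic point of the induced dynamics on prime ends. Otherwise it is *hyperbolic*. Following [LMM], a homeomorphism of the sphere taking $J$ to $J'$ is *type-preserving* if it induces a bijection between the parabolic prime ends. It is *weakly type-preserving* if it sends parabolic prime ends to parabolic ones. For Kleinian groups, the parabolic prime ends are the cusps of the component stabilizers.

### Previous results

McMullen [Mc] proved a universality theorem for the cauliflower. Luo, Mj and Mukherjee [LMM] proved that $J(z^2-\frac34)$ is quasiconformally equivalent to:

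- the limit set of every geometrically finite Bers boundary group of a compact surface;
- every fat Basilica Julia set for which $\Omega$ is attracting. Here *fat* means that the bubbles are quasidisks and touch tangentially.

They also classified subhyperbolic Basilicas and one parabolic cubic family, and remarked that their method extends to rabbits. They made three conjectures about geometrically finite Julia sets and limit sets.

- **Conjecture 1.7.** Basilicas related by a type-preserving homeomorphism are quasisymmetrically equivalent.
- **Conjecture 1.14.** The same holds for all such sets of conformal dimension one. In particular, homeomorphic hyperbolic Julia sets of conformal dimension one are quasisymmetrically equivalent.
- **Conjecture 1.9.** If there is a weakly type-preserving homeomorphism from one Basilica to another, then there is a David homeomorphism from the first to the second.

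Haïssinsky and Luo [HL] have since established universality for pairs of Kleinian groups. Two carpet-free geometrically finite limit sets are quasiconformally equivalent if a homeomorphism of the sphere matches them together with their parabolic points and ranks.

To my knowledge, all three conjectures remained open for rational maps. Related results concern quasisymmetry groups [BF], uniformization by round disks [LN], and homeomorphism types of quadratic Julia sets [DT]. The homeomorphic but inequivalent hyperbolic Julia sets of [HP] are Cantor sets of circles, of conformal dimension greater than one.

### New results

**Theorem A.** *Let $J,J'$ be cactus Julia sets of geometrically finite rational maps.*

1. *Every quasiconformal homeomorphism of the sphere taking $J$ to $J'$ is type-preserving.*
2. *Every type-preserving homeomorphism taking $J$ to $J'$ is a uniform limit, on $J$, of quasiconformal homeomorphisms of the sphere taking $J$ to $J'$.*

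*In particular, $J$ and $J'$ are quasiconformally equivalent if and only if they are related by a type-preserving homeomorphism.*

The degrees, the parabolic cycles and the number of bubbles at a point are arbitrary, and $J$ may contain critical points. Part 1 shows that a Basilica with a parabolic cycle is never equivalent to $J(z^2-1)$, which corrects an aside in [LMM, Remark 1.10].

**Corollary.**

1. *Conjecture 1.7 holds for two Julia sets, and for a Julia set and a Kleinian limit set. With [HL], it therefore holds for all rational maps and Kleinian groups.*
2. *The remaining fat Basilica Julia sets, those for which $\Omega$ is parabolic, are all quasiconformally equivalent to one another.*

The chain condition in the definition of a cactus cannot be dropped.

**Theorem B.** *There are hyperbolic polynomials $f_m$ of degree $2^m+1$, $m\ge1$, with connected Julia sets of conformal dimension one, such that any two of these Julia sets are related by a homeomorphism of the sphere but no two are quasisymmetrically equivalent. Thus Conjecture 1.14 is false.*

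**Theorem C.** *The map $R(z)=z+3/z+1/z^2$ is geometrically finite and $J(R)$ is a Basilica. Every homeomorphism of the sphere taking $J(z^2-\frac34)$ to $J(R)$ is weakly type-preserving, and none is a David homeomorphism. Thus Conjecture 1.9 is false.*

**Sources of ideas.** From [LMM] we take the use of piecewise dynamical subdivisions with equal expansion on the two sides of a break point. The zooming argument for Theorem A(1) follows [Mc, LMM]. The colored matching in §3 is inspired by Behrstock and Neumann [BN], and the absolute continuity argument in §5 by Jones and Smirnov [JS]. The invariant behind Theorem B is analogous to the stretch factors of Cashen and Martin [CM].

## 2. The structure of a cactus

Let $J$ be a cactus for $f$, and put $K=\hat{\mathbb C}\setminus\Omega$. By [TY], $J$ is locally connected. Write $S_W$ for the circle of prime ends of a Fatou component $W$, and call the prime ends of $\Omega$ *outer*. We use the following standard facts [DH, Mi].

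- The bubbles are Jordan domains whose diameters tend to zero. Their union is dense in $K$, and their boundaries are the only Jordan curves in $J$.
- The number of outer prime ends landing at $x$ equals the number of components of $K\setminus\{x\}$.
- For a bubble $U$, each component of $K\setminus\overline U$ is attached to $\overline U$ at one point. Collapsing these components induces a monotone map $S_\Omega\to\partial U$. We orient the circles compatibly.

A *contact point* lies on at least two bubble boundaries. A *tip* is a point of $J$ that lies on none. The incidence graph of bubbles and contact points is connected by hypothesis, and it is a tree because $K$ is full.

Each component of $K\setminus\{x\}$ contains a bubble. By the chain condition, a contact point therefore carries as many outer prime ends as bubbles, and every other point of $J$ carries one. Preimages of contact points are contact points, so these are dense in $J$. The set of tips is completely invariant.

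**Lemma 2.1.** *Every contact point eventually maps to a critical point or to a common boundary point of two periodic bubbles. Every bubble at a periodic point is periodic. Only finitely many bubbles meet at any point.*

*Proof.* If $x$ is not critical, then $f$ maps the bubbles at $x$ bijectively to those at $f(x)$. Since all bubbles are eventually periodic, the first two claims follow. In particular, contact points have finite orbits. There are finitely many periodic bubbles, so the third claim follows by pulling back. ∎

### Marked points

Fix a contact point $x_*$. The *root* $\rho_U$ of a bubble $U$ is the first contact point on the tree path from $U$ to $x_*$. Every non-tip point $x\ne x_*$ of $J$ lies on exactly one bubble of which it is not the root. We call this bubble its *carrier*.

Let $X$ consist of the forward orbits of:

- $x_*$, the critical points in $J$, and the parabolic periodic points;
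- the common boundary points of periodic bubbles;
- the roots of the finitely many bubbles that meet the postcritical set.

For each cycle of bubbles, add to $X$ one further *auxiliary* periodic cycle on its boundary. The set $X$ is finite. Critical points in $J$ carry several outer prime ends, so they are contact points. Hence the only possible tip in $X$ is the parabolic fixed point of $\Omega$.

The *level* of $x$ is $\ell(x)=\min\{n\ge0:f^n(x)\in X\}$, and $x$ is *marked* if its level is finite. A prime end has the level of its landing point. All contact points and all parabolic prime ends are marked. A tip is marked exactly when its prime end is parabolic. An *$n$-tile* of $S_W$ is a component of the complement of the finite set $\{\ell\le n\}$.

In Riemann coordinates, $f$ induces Blaschke products between the circles $S_W$. We denote them all by $F$. The return map of a periodic circle has that circle as its Julia set. At a periodic parabolic prime end it has the form
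$$u\mapsto u+cu^3+\cdots,\qquad c>0,\tag{1}$$
in a real local coordinate. Indeed, the hyperbolic distance between successive points of an orbit in a parabolic basin tends to zero, and this excludes an attracting or double fixed point on the circle.

Consequently marked points are dense in every circle, and the images of any interval eventually cover whole circles. For large $n$, the map $F^n$ takes each $n$-tile of $S_W$ homeomorphically onto one of the finitely many $0$-tiles of periodic circles.

### Pieces

An *arc* is an open subarc $\alpha$ of some $\partial U\setminus\{\rho_U\}$ with marked endpoints. Its *piece* $P(\alpha)$ is the union of $\alpha$ and the components of $K\setminus\overline U$ attached to points of $\alpha$. The closure of the piece is obtained by adding the endpoints of $\alpha$. The outer prime ends landing in $P(\alpha)$ form an open interval $\hat\alpha$.

The piece $Y_U=P(\partial U\setminus\{\rho_U\})$ is a *limb*, rooted at $\rho_U$. A non-tip point lies in finitely many limbs. A tip lies in an infinite nested sequence of limbs, which shrink to it. The *depth* $d(P)$ of a piece is the least level of a non-tip point in it.

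An *isomorphism* $P(\alpha)\to P(\alpha')$, between pieces of the same or different cacti, is an increasing bijection $\hat\alpha\to\hat\alpha'$ such that:

- it descends to a bijection, hence a homeomorphism, $P(\alpha)\cap J\to P(\alpha')\cap J'$;
- this homeomorphism takes $\alpha$ to $\alpha'$;
- it preserves the types of all prime ends, outer or not, that land in the piece.

**Lemma 2.2.** *If $d(P)\ge2$, then $f$ restricts to an isomorphism of $P$ onto a piece of depth $d(P)-1$. It is conformal on each bubble in $P$, and it takes limbs to limbs.*

*Proof.* No point of $P\cap J$ is critical or maps to $x_*$. We claim that, for each non-tip $y\in P\cap J$, the carrier of $y$ maps to the carrier of $f(y)$. If not, take a counterexample with $f(y)$ closest to $x_*$ in the tree. Some bubble $W$ rooted at $y$ then maps onto the carrier $V$ of $f(y)$. So $\partial W\setminus\{y\}\subset P$ contains a preimage of $\rho_V$, and this is a closer counterexample.

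Write $P=P(\alpha)$ with $\alpha\subset\partial U$. By the claim, $\alpha$ contains no preimage of $\rho_{f(U)}$. It therefore maps injectively onto an arc, which is all of $\partial f(U)\setminus\{\rho_{f(U)}\}$ if $P$ is a limb. The bubbles rooted at $y\in\alpha$ correspond bijectively to those rooted at $f(y)$, and the same reasoning applies to their limbs.

By induction along the tree, $f$ has degree one on each bubble in $P$ and maps the non-tip points of $P$ bijectively to those of $P(f\alpha)$. Finally, $F$ is injective on $\hat\alpha$, because this interval contains no preimage of a prime end at $x_*$. Its image is $\widehat{f\alpha}$, because prime ends at contact points are dense. ∎

There are finitely many limbs of depth at most one. So Lemma 2.2 gives a constant $C_1\ge0$ with
$$\ell(\rho_U)\le d(Y_U)+C_1\quad\text{for every bubble }U.\tag{2}$$
It follows that
$$\text{if all points of }\alpha\text{ have level}>j,\text{ then }d(P(\alpha))>j-C_1.\tag{3}$$

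A tip $t\in P$ is *old in $P$* if $\ell(t)<d(P)$. A piece has at most one old tip, since $f^{d(P)-1}$ is injective on $P$ and sends old tips to the only tip in $X$.

### Colors

The *color* of a non-tip point $x\neq x_*$ is the list of the types of the prime ends at $x$ and the isomorphism classes of the limbs rooted at $x$. The list is taken in cyclic order, starting from the carrier. The color is *trivial* if there are no limbs and both prime ends are hyperbolic. Unmarked points have trivial color, and isomorphisms preserve colors.

A color is *generic* for $U$ if it occurs infinitely often on $\partial U\setminus\{\rho_U\}$. The points of this set with non-generic colors are *exceptional*.

**Lemma 2.3.** *There are finitely many colors, and the trivial color is generic for every bubble. There is a constant $N\geq 1$ with the following property. For each bubble $U$ and all $n\ge n_0(U)$, every $n$-tile of $\partial U$ contains a point of each generic color with level at most $n+N$.*

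*Proof.* Put $n_1=C_1+2$. If $n_1<\ell(x)<\infty$, then $x$ is not critical, and by (2) the limbs rooted at $x$ have depth at least two. By Lemma 2.2, $f$ preserves the color of $x$ and maps its carrier to that of $f(x)$. So the color of any marked point occurs at level at most $n_1$, and there are finitely many colors. The iterated preimages of the auxiliary cycles give infinitely many marked points of trivial color on every bubble.

A generic color of $U$ therefore occurs on $\partial U$ at arbitrarily large finite levels. Hence it occurs at a point $y$ of level $n_1$ whose carrier $V$ is a periodic bubble in the orbit of $U$. All iterated preimages of $y$ have this color.

Let $T$ be an $n$-tile of $\partial U$, with $n$ large. Then $f^n(T)$ is one of finitely many $0$-tiles, so $f^{n+k}(T)=\partial V$ for some uniformly bounded $k$. Thus $T$ contains a preimage of $y$ of level $n+k+n_1$. ∎

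In particular, each bubble has finitely many exceptional points, and they are marked. A color is generic exactly when it occurs infinitely often on any given arc of the bubble.

## 3. Matched subdivisions

Now consider two cacti. Choose $C_1$ and $N$ valid for both, and put $C_0=4N+C_1$. A piece $P$ is a *cell* if its endpoints have level at most $d(P)+C_0$. By (2), every limb is a cell.

*Cutting* $P(\alpha)$ at a marked point $x\in\alpha$ replaces it by the pieces of the two subarcs and the limbs rooted at $x$. The new pieces are ordered along $\hat\alpha$. A *matched cut* of two pieces cuts them at points of the same color and pairs the new pieces in order.

Two arcs are *alike* if they contain no exceptional points and carry the same set of colors. By Lemma 2.3, subarcs of alike arcs are alike.

**Lemma 3.1.** *Alike arcs have isomorphic pieces.*

*Proof.* In both arcs, the marked points of each color form a countable dense set. Cantor's back-and-forth argument gives an increasing color-preserving bijection between the marked points. It extends to a color-preserving homeomorphism of the arcs. Extend this by isomorphisms between corresponding limbs. ∎

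The next lemma is the key step. The constant $C_0$ in its conclusion does not depend on the given arcs.

**Lemma 3.2.** *Let $\alpha,\alpha'$ be alike, and let $D,D'$ be integers. For every sufficiently large integer $L$, finitely many matched cuts divide $P(\alpha)$ and $P(\alpha')$ into pairs of isomorphic cells such that:*

(a) *the first and last cells are distinct, and their depths are within $C_0$ of $D+L$ in $P(\alpha)$ and within $C_0$ of $D'+L$ in $P(\alpha')$.*

*Proof.* Fix $n$ so large that Lemma 2.3 applies to both bubbles, the four endpoints have level at most $n$, and both arcs contain points of level at most $n$. Cut both arcs at all such points. The resulting arcs are $n$-tiles, and their pieces are cells by (3). Let $u$ and $u'$ be the words formed by the colors of the cut points.

We can insert any word of generic colors at either end $a$ of $\alpha$. Let $T_j\subset\alpha$ be the $j$-tile adjacent to $a$. For a word of length $m$, choose integers
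$$n=j_1<\dots<j_m,\qquad N\le j_{i+1}-j_i\le3N.$$
Choose $z_i\in T_{j_i}$ of the required color and of level at most $j_i+N$. Then $z_i\notin T_{j_i+N}$, so the points $z_1,\dots,z_m$ move monotonically toward $a$.

Each new subarc lies in some $T_{j_i}$ and has endpoints of level at most $j_i+4N$. By (3), its piece is a cell. The subarc between $a$ and $z_m$ lies in $T_{j_m}$ and contains $T_{j_m+N}$. The depth of its piece is therefore between $j_m-C_1$ and $j_m+2N$. Note that $j_m-n$ can be any integer in $[(m-1)N,\,3(m-1)N]$. The same construction works for $\alpha'$.

Let $v$ consist of $\lfloor L/(2N)\rfloor$ copies of the trivial color. In $\alpha$, insert $v$ on the left and $u'v$ on the right. In $\alpha'$, insert $vu$ on the left and $v$ on the right. Both arcs now read $vuu'v$, so the cuts are matched.

Each inserted word has length $L/(2N)+O(1)$. For large $L$ we can therefore take $j_m=D+L$ at both ends of $\alpha$, and $j_m=D'+L$ at both ends of $\alpha'$. Paired limbs are isomorphic by the definition of color. The other pairs are isomorphic by Lemma 3.1. ∎

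**Lemma 3.3.** *Let $\phi:P\to P'$ be an isomorphism, let $E\subset P$ be a finite set of contact points, and let $D,D'$ be integers. For every sufficiently large $L$, finitely many matched cuts divide $P,P'$ into pairs of isomorphic cells satisfying* (a) *and the following.*

(b) *Each $x\in E$ is cut, and is matched with $\phi(x)$.*

(c) *If $t$ is old in $P$, or $\phi(t)$ is old in $P'$, then $t$ and $\phi(t)$ are the old tips of a pair of the new cells. These two cells are limbs rooted at points of $P$ and $P'$.*

*Proof.* There are at most two tips $t$ as in (c), and for each of them both $t$ and $\phi(t)$ are marked. The depths of the nested limbs around a tip tend to infinity. So we can choose limbs $Y_t\ni t$ rooted in $P$, disjoint from each other and from $E$, such that $t$ is old in $Y_t$ and $\phi(t)$ is old in $\phi(Y_t)$.

Cut at the points of $E$, at the roots of the $Y_t$, and at the contact points of $P$ on the tree paths leading to these points. Make these cuts in tree order, and copy them to $P'$ by $\phi$. Each $Y_t$ is now one of the pieces.

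From now on, leave untouched every piece that is a limb rooted in $P$. Cut the other pieces at the exceptional points of their arcs, and again copy by $\phi$. The remaining pairs of arcs are alike. Apply Lemma 3.2 to each pair. ∎

## 4. A criterion for quasisymmetry

Fix a Fatou component $W$ and identify $S_W$ with the unit circle. A *grid* is a sequence of finite partitions of $S_W$ into open intervals, each refining the previous one. The partitions are called *generations*, and the endpoints of the intervals are called *vertices*. We require integers $D(I)$ and a constant $M$ such that:

- **(G1)** The endpoints of $I$ have level at most $D(I)+M$, and the points of $I$ have level at least $D(I)-M$.
- **(G2)** Each $I$ has at least two children, and $|D(I')-D(I)|\le M$ for each child $I'$.
- **(G3)** $|D(I)-D(I')|\le M$ whenever $I,I'$ belong to the same generation and share a hyperbolic endpoint.

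**Proposition 4.1.** *A type-preserving homeomorphism $\eta:S_W\to S_{W'}$ that carries a grid to a grid, generation by generation, is quasisymmetric.*

*Proof.* Constants may depend on the two grids. In particular, finitely many intervals or levels can be disregarded in any estimate. For a marked point $x$, put $r(x)=|(F^{\ell(x)})'(x)|^{-1}$.

**Step 1: distortion.** Fix an integer $A\geq 1$. We need two estimates, with constants depending on $A$.

**(D)** *Suppose a closed interval $I$ is a union of at most $A$ closed $n$-tiles and contains no parabolic point of level less than $n-A$. Then $|(F^n)'|\asymp|I|^{-1}$ on $I$.*

Indeed, $F^{n-A-1}$ maps each of these tiles onto one of finitely many closed tiles that contain no periodic parabolic point. The postcritical sets of the Blaschke products accumulate on the circles only at such points. So (D) follows from Koebe's theorem and the fact that $|F'|\asymp1$ on the circles.

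**(P)** *Let $x$ be parabolic of level $m$, and let $T_n$ be the $n$-tile on one side of $x$. For all $j$ larger than a constant,*
$$|T_{m+j}|\asymp r(x)j^{-1/2},$$
*and $r(y)\asymp r(x)j^{-3/2}$ for each $y\in T_{m+j}$ of level at most $m+j+A$.*

To see this, choose $N'$ so that every $n$-tile contains a point of level at most $n+N'$. Then $\overline{T_{m+N'}}$ contains no point of level less than $m$. By (D), $F^m$ has bounded distortion on it. This reduces (P) to finitely many points $x$, and then to periodic ones.

At a periodic point, the tiles are successive pullbacks under (1), and $y$ is a pullback of one of finitely many points. The $i$-th inverse iterate of (1) at a given small $u\ne0$ has size $\asymp i^{-1/2}$ and derivative $\asymp i^{-3/2}$. This proves (P).

**Step 2: the geometry of a grid.** By (G1) and (G2), the least level in $I$ differs from $D(I)$ by at most $2M$. After increasing $M$, we may assume that $D(I)$ is this least level.

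Then $I$ lies in a $(D(I)-1)$-tile, so it contains boundedly many points of level at most $D(I)+O(1)$. In particular, it has boundedly many children. Along a descending chain of intervals, $D$ is nondecreasing and increases within a bounded number of generations. Hence every marked point becomes a vertex, and the mesh tends to zero.

If a vertex $x$ first appears in generation $k$, write $I_j^\pm(x)$ for the two intervals of generation $k+j$ adjacent to it. Then $D(I_0^\pm(x))=\ell(x)+O(1)$, and $D(I_j^\pm(x))-\ell(x)\asymp j$ for large $j$.

Call $I_j^\pm(x)$ a *cusp interval* if $x$ is parabolic and $j\ge1$. Call all other intervals *regular*. Each interval has at most one endpoint from an earlier generation, so a cusp interval determines $x$ and $j$.

Let $s(I)=r(y)$, where $y$ is the first vertex of the next generation inside $I$. We have the following estimates.

- **(E1)** $s(I)\asymp s(I')$ if $I'$ is a child of $I$, or if $I,I'$ are as in (G3).
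- **(E2)** $|I|\asymp s(I)$ if $I$ is regular.
- **(E3)** $|I|\asymp r(x)j^{-1/2}$ and $s(I)\asymp r(x)j^{-3/2}$ if $I=I_j^\pm(x)$ is a cusp interval.

For (E1), apply (D) to the closed interval joining the two vertices that define $s(I)$ and $s(I')$. For (E2), apply (D) to $\overline I$. This is allowed because a parabolic endpoint of a regular interval lies in its parent, and so has level at least $D(I)-M$. For (E3) with $j$ bounded, again apply (D) to $\overline I$. For large $j$, use (P) and the inclusions $T_{D(I)+M}\subset I\subset T_{D(I)-1}$.

Put $\sigma(I)=s(\eta I)/s(I)$. Since $\eta$ preserves types, (E2) and (E3) give
$$|\eta I|/|I|\asymp\sigma(I)\quad\text{for every grid interval }I.$$
At a parabolic vertex $x$ we also get
$$\sigma(I_j^\pm(x))\asymp r(\eta x)/r(x)\quad\text{for all }j\ge0.\tag{4}$$

**Step 3: adjacent arcs.** Let $A_1,A_2$ be adjacent intervals of the circle, both of length $t$. Call the maximal grid intervals of length at most $t/4$ *stopping intervals*. They form a finite partition. Those contained in $A_i$ have total length at least $t/2$, and those meeting $A_i$ have total length at most $3t/2$. It suffices to show that the values of $\sigma$ on all stopping intervals meeting $A_1\cup A_2$ are comparable.

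*Adjacent stopping intervals have comparable $\sigma$.* Write them as $I_j^-(x)$ and $I_{j'}^+(x)$, with $j\le j'$, say. If $x$ is parabolic, use (4). If $x$ is hyperbolic, the intervals $I_i^+(x)$ with $i\ge1$ are regular. Every child of a regular interval takes up a definite fraction of it, so their lengths decrease geometrically. Moreover,
$$|I_{j+1}^+(x)|\asymp s(I_j^-(x))\lesssim t.$$
Hence $j'\le j+O(1)$, and (E1) applies.

*For a fixed small $\varepsilon$, each stopping interval lies in a block.* Here a block is a run of consecutive stopping intervals of total length at least $\varepsilon t$ on which the values of $\sigma$ are uniformly comparable.

A stopping interval $I$ with $|I|\ge\varepsilon t$ is itself a block. Otherwise its parent $Q$ satisfies $|Q|>t/4$ and $s(Q)\lesssim\varepsilon t$. For small $\varepsilon$, (E2) forces $Q$ to be a cusp interval, say $I_j^+(x)$.

For $i\ge j$, each child of $I_i^+(x)$ other than $I_{i+1}^+(x)$ is regular or has the form $I_1^\pm(y)$. Its length is therefore $\asymp s(I_i^+(x))\lesssim\varepsilon t$, which is at most $t/4$ for small $\varepsilon$. So every stopping interval in $Q$ is a child of some $I_i^+(x)$. By (4) and (E1), these intervals form a block.

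The stopping intervals meeting $A_1\cup A_2$ are covered by $O(1/\varepsilon)$ blocks, with consecutive blocks overlapping or adjacent. Thus $|\eta A_1|\asymp|\eta A_2|$. ∎

## 5. Proof of Theorem A

Let $J=J(f)$ and $J'=J(g)$. Conjugate both maps so that $\infty$ is a critical point in the completely invariant component. Any homeomorphism of the sphere taking $J$ to $J'$ takes $\Omega$ to $\Omega'$, since these are the only non-Jordan components.

We first prove part 2. Let $h$ be type-preserving, and use $h(x_*)$ as the base point of $J'$.

### Step 1: finitely many subdivision rules

The map $h$ gives isomorphisms between the limbs rooted at the two base points. Apply Lemma 3.3 to them, with $\phi=h$ and an arbitrary finite set $E$ of contact points. The resulting pairs of cells form generation $0$.

A *weight* for a cell $P$ is an integer $D$ with $|D-d(P)|\le C_0$. In generation $0$, take $D=d(P)$. The *model* of a weighted cell $(P,D)$ is
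$$(f^nP,\ D-n),\qquad n=\max(d(P)-1,0).$$
By Lemma 2.2, this is a weighted cell of depth at most one that is isomorphic to $P$. Old tips correspond under this isomorphism. The endpoints of a model have level at most $C_0+1$, so there are finitely many models. The same holds for $g$.

Call a pair of cells *locked* if both have old tips and some isomorphism matches these tips. For each pair of isomorphic models, fix an isomorphism $\phi$, matching the old tips if the pair is locked. Choose one $L$ that is large enough for all these pairs. For each pair, fix a subdivision given by Lemma 3.3, with $E=\emptyset$ and with $D,D'$ the two weights.

Give the first and last children the weight $D+L$ on the side of $f$, and $D'+L$ on the side of $g$. Give every other child its depth as weight. To pass from one generation to the next, subdivide each pair by pulling back the subdivision of its pair of models.

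Define the *poles* of a cell to be its endpoints, together with its old tip if its pair is locked. There is a constant $M$ for which the following hold.

**(i)** *The depth and weight of a child differ from those of its parent by at most $M$.* This holds because there are finitely many rules.

**(ii)** *Every marked non-tip point other than the base point is eventually cut.* Otherwise it would lie in infinitely many strictly nested cells of bounded depth, but there are only finitely many cells of bounded depth. It follows that depths tend to infinity, and diameters tend to zero, uniformly with the generation.

**(iii)** *Every marked tip is eventually the old tip of a locked pair. It then stays locked to the same partner.* By (ii), the tip eventually becomes old. Now apply (c) and the choice of $\phi$.

**(iv)** *Every marked point of $\overline P$ other than a pole has level at least $d(P)-M$.* Only an old tip $t$ of an unlocked cell needs checking. By (c), $t$ was not old in the parent of $P$. So (i) gives the bound. The finitely many cells of generation $0$ only affect $M$.

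### Step 2: a homeomorphism of Julia sets

The matched cuts give an order-preserving bijection between dense subsets of $S_\Omega$ and $S_{\Omega'}$. Extend it to a homeomorphism of circles. It matches the prime ends at each contact point with those at its partner, so it descends to a homeomorphism $H:J\to J'$.

The map $H$ matches paired cells and their poles. It preserves types, since cuts preserve colors and marked tips are matched by (iii).

On the outer prime ends at $E$, the map $H$ agrees with $h$. By taking these prime ends sufficiently dense, we can make $H$ as close to $h|_J$ as we wish.

### Step 3: extension to the Fatou components

On $S_\Omega$, take the intervals $\hat\alpha$ of the cells of each generation, and split those of locked cells at their old tips. On a bubble boundary, take the arcs of the cells that lie on it, starting with the first generation in which there are any. Give each interval the weight of its cell.

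These partitions are grids. Condition (G1) follows from the definition of a cell and from (iv). Condition (G2) follows from (i), (a) and (c).

For (G3), note that a hyperbolic vertex is not a tip. When it first appears, the cells on its two sides have a common parent or belong to generation $0$. So their weights differ by a bounded amount. In each later generation, both weights increase by exactly $L$.

By Proposition 4.1, $H$ induces a quasisymmetric map on every circle of prime ends. We claim that these maps fall into finitely many classes up to composition with automorphisms of the disk.

Suppose the root of a bubble $U$ is cut when the pair $(P,P')$ is subdivided. Let $f^n$ and $g^{n'}$ take this pair to its models. The models of a pair determine the models of all its descendants. Hence $g^{n'}\circ H\circ(f^n|_P)^{-1}$ depends only on the pair of models. Also, $f^n$ maps $U$ conformally onto one of finitely many bubbles, and $g^{n'}$ does the same to its partner. Only finitely many bubbles are not of this kind, so the claim follows.

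The Beurling–Ahlfors theorem now extends $H$ over all Fatou components, with a uniform bound on the dilatation. We may arrange that $H(\infty)=\infty$. The extension is a homeomorphism of the sphere, because the diameters of the bubbles tend to zero.

### Step 4: quasiconformality across $J$

Call a cell of generation at least two *good* if its closure contains no pole of its grandparent. Its partner is then good too.

*Every unmarked $z\in J$ lies in good cells of arbitrarily high generation.* Let $P_k$ be the cell of generation $k$ containing $z$. By (a) and (c), $\overline{P_{k+1}}$ contains at most one pole of $P_k$, and such a point is also a pole of $P_{k+1}$. If no $P_k$ with $k$ large were good, one fixed pole would therefore lie in every $\overline{P_k}$. It would equal $z$, but poles are marked.

*Good cells of high generation satisfy*
$$(\operatorname{diam}P)^2\lesssim\operatorname{area}(P\setminus J).\tag{5}$$
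Indeed, (i) and (iv), applied to the grandparent, show that all points of $\overline P$ have level at least $d(P)-3M$. Put $n=d(P)-3M-1$. Then $f^n$ maps $P$ homeomorphically onto one of finitely many pieces $P^*$, and $\overline{P^*}\cap X=\emptyset$.

The set $\Omega\cup X\cup\bigcup_{\rho_U\in X}U$ is connected, misses $\overline{P^*}$, and contains the closure of the postcritical set. So $\overline{P^*}$ has a simply connected neighborhood that misses this closure. The inverse of $f^n|_P$ extends univalently to that neighborhood, and it omits the critical point $\infty$. Since $P^*$ contains a bubble, Koebe's theorem gives (5).

Let $\mathcal G_k$ be the set of maximal good cells among those of generation at least $k$. They are disjoint and cover $J$ up to a countable set. Each bubble lies in cells of only finitely many generations, so (5) gives
$$\sum_{P\in\mathcal G_k}\big((\operatorname{diam}P)^2+(\operatorname{diam}P')^2\big)\longrightarrow0,$$
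where $P'$ is the partner of $P$. In particular, $J$ has zero area.

Let $\Lambda_y$ be the horizontal line at height $y$. Then
$$\int\sum_{P\in\mathcal G_k,\ P\cap\Lambda_y\ne\emptyset}\operatorname{diam}P'\,dy\ \le\ \sum_{P\in\mathcal G_k}\operatorname{diam}P\,\operatorname{diam}P'\ \longrightarrow0 .$$
By Fatou's lemma, $H(\Lambda_y\cap J)$ has length zero for almost every $y$.

Off $J$, the function $|DH|^2$ is bounded by a constant times the Jacobian, so it is integrable on bounded sets. For almost every $y$ and all $z,w\in\Lambda_y$, it follows that
$$|H(z)-H(w)|\le\int_{[z,w]\setminus J}|DH|<\infty .$$
The same holds for vertical lines. So $H$ is absolutely continuous on almost every such line and has bounded dilatation almost everywhere. Hence $H$ is quasiconformal. This proves part 2.

### Proof of part 1

Say that *bubbles are visible* at $x\in J$ if there are $c>0$, radii $r_k\to0$, and bubbles in $B(x,r_k)$ that contain disks of radius $cr_k$. This property is preserved by quasiconformal maps. It holds at $x$ exactly when it holds at $f(x)$, since $f$ is locally a power map.

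Bubbles are not visible at a parabolic periodic point. There the attracting petals cover a small punctured neighborhood, apart from arbitrarily thin sectors around the repelling directions.

Bubbles are visible at a repelling periodic point, by linearization. If $x\in J$ has an infinite orbit, that orbit cannot converge to a repelling or parabolic cycle. It therefore accumulates at a point of $J\setminus X$. A small disk about that point misses the postcritical set and contains a bubble. Its pullbacks along the orbit shrink to $x$, and Koebe's theorem shows that bubbles are visible at $x$.

So a quasiconformal map preserves the set of iterated preimages of parabolic points. All parabolic prime ends land at such points. We claim that a prime end at such a point $x$ is parabolic exactly when some path converging to it satisfies
$$\operatorname{dist}(z,J)\ge c|z-x|$$
for some $c>0$. This condition is also invariant under $f$ and under quasiconformal maps. So the claim proves part 1, and it suffices to check it for periodic $x$.

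The set $J$ meets every small circle about $x$ within each thin repelling sector. If there are several petals, this holds because adjacent petals lie in different Fatou components. If there is one petal, it holds because $J$ is connected. So a path as above eventually lies in an attracting petal. It then converges to the same prime end as the orbits in that petal, and this prime end is parabolic. Conversely, each parabolic prime end at $x$ is periodic and is reached along an attracting direction. ∎

## 6. The Corollary and Theorem C

**Lemma 6.1.** *Suppose that, in two cacti, each contact point lies on exactly two bubbles. Then a homeomorphism of the sphere takes one cactus to the other. It can be chosen to match any prescribed countable dense sets of tips.*

*Proof.* Every arc contains contact points, since its piece does. Starting from the limbs at the base points, make simultaneous cuts at contact points. Go back and forth, so that every contact point on either side is eventually cut.

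Between these cuts, treat the prescribed tips on both sides in turn. For a tip that is not yet matched, cut until its piece contains no previously matched tip. Match it with any prescribed tip in the partner piece. Whenever a pair of pieces containing matched tips is to be cut, first cut it at the two points where the limbs containing those tips are attached.

As in Step 2 of §5, we obtain a homeomorphism of the Julia sets. Extend it radially over the Fatou components. ∎

**Proof of the Corollary.** For two Julia sets, part 1 is Theorem A. Suppose instead that $J(f)$ is related by a type-preserving homeomorphism to a Basilica limit set $\Lambda$. Then $\Lambda$ comes from a Bers boundary group of a surface $\Sigma$. By [LMM, §5], its parabolic prime ends are of two kinds:

- the bubble prime ends at the contact points;
- both prime ends at the points coming from cusps of $\Sigma$, each of which lies on exactly one bubble.

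If $\Sigma$ is compact, the quasiconformal map from $\Lambda$ to $J(z^2-\frac34)$ given by [LMM] is therefore type-preserving. Apply Theorem A to $J(f)$ and $J(z^2-\frac34)$.

If $\Sigma$ is not compact, then $\Omega$ is parabolic. Its parabolic point $a$ lies on exactly one bubble $V$, and $a$ is also the parabolic point of $V$. A contact point on $\partial V$ is parabolic for $V$, so it eventually maps to $a$. Its outer prime ends are then parabolic, contrary to the list above. So this case does not occur.

For part 2, we use three facts from [LMM, §6] about a fat Basilica with $\Omega$ parabolic. It contains no critical point. Every contact point eventually maps to a parabolic fixed point whose two petals lie in the two bubbles there. The parabolic point of $\Omega$ is a tip.

Any other parabolic point would have one petal, so its bubble would not be a quasidisk. Thus the parabolic prime ends are the bubble prime ends at contact points, together with those at a countable dense set of tips. Apply Lemma 6.1 and Theorem A. ∎

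**Proof of Theorem C.** The point $\infty$ is parabolic for $R$, with two attracting directions, both real. We have
$$R'(z)=\frac{(z+1)^2(z-2)}{z^3}.$$
The remaining critical point is the double pole $0$. So $R$ is geometrically finite.

The two immediate basins are $\Omega\supset(-\infty,-\frac13)$ and $U\supset(0,\infty)$. Each contains a single critical point. Pulling back a petal therefore exhausts each by disks, so both are simply connected. Their degrees are three and two. Hence $\Omega$ is completely invariant, $J(R)$ is connected, and $U$ is the only periodic bubble.

The other preimage of $U$ touches $U$ at $0$. Lifting chains inductively shows that every bubble is joined to $U$, so $J(R)$ is a cactus. By Lemma 2.1, $\infty$ lies on only one bubble, and the contact points are the iterated preimages of $0$. Each of them lies on two bubbles and has four parabolic prime ends.

By Lemma 6.1, $J(R)$ is a Basilica. All parabolic prime ends of $J(z^2-\frac34)$ land at contact points. So every homeomorphism $\phi$ of the sphere taking that set to $J(R)$ is weakly type-preserving.

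Suppose that such a $\phi$ is David. This means that $\phi\in W^{1,1}_{\rm loc}$ and that its dilatation $K_\phi$ is exponentially integrable. Put $x=-\frac12$ and $y=\phi(x)$. By [HK], for $z$ near $x$,
$$|\phi(z)-y|\ge\exp\big(-C\log^2|z-x|\big).\tag{6}$$

In the coordinate $\zeta=(z-x)^{-2}$, the second iterate of $z^2-\frac34$ is $\zeta+4+O(|\zeta|^{-1/2})$. Consider an orbit that starts at a large $\zeta$ with $\operatorname{Re}\zeta<0$. Its imaginary part changes by $O(|\zeta|^{1/2})$ before it reaches the right half-plane. So it enters a petal if $|\operatorname{Im}\zeta|\ge C'|\zeta|^{1/2}$, with $C'$ a large constant. Hence, for a large constant $C''$ and small $s$, the arc
$$\gamma_s=\{x+se^{i\theta}:|\theta-\tfrac\pi2|\le C''s\}$$
joins the two bubbles at $x$.

An iterate of $R$ maps $y$ to $\infty$ with local degree two. The two bubbles at $y$ therefore lie asymptotically in opposite quadrants. So $\arg(\phi-y)$ changes by at least $1$ along $\gamma_s$.

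Let $E=\bigcup_{r<s<2r}\gamma_s$, whose area is comparable to $r^3$. Integrating over $s$ and applying Cauchy–Schwarz gives
$$r^2\le\Big(\int_E\frac{|D\phi|}{|\phi-y|}\Big)^2\le\int_EK_\phi\cdot\int_{\phi(E)}\frac{dA(w)}{|w-y|^2}.$$
The first factor on the right is $O(r^3\log\frac1r)$, by Jensen's inequality. The second is $O(\log^2\frac1r)$, by (6). This is impossible as $r\to0$. ∎

## 7. Proof of Theorem B

We glue two Basilicas at a fixed point and run the dynamics at different speeds on the two sides.

Let $q(z)=z^2-1$. Let $\beta$ be the landing point of its ray of angle zero, which is a tip. Put $\mathcal B=\bigcup_nq^{-n}(\beta)\setminus\{\beta\}$. Neither the filled Julia set $K(q)$ nor $\mathcal B$ changes when $q$ is replaced by an iterate.

### The polynomials

Let $k=2^m$ and $b(z)=z^k(k+1-kz)$. The finite critical points of $b$ are the fixed points $0$ and $1$, of local degrees $k$ and $2$. Their bubbles touch at the unique fixed point in $(0,1)$.

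All $k+1$ preimages of this fixed point lie on these two bubbles. Lifting chains shows that $J(b)$ is a cactus. By Lemma 2.1, exactly two external rays land at the fixed point. Both rays are fixed, and together they separate the two bubbles.

Put $a_0=m$ and $a_1=1$. We tune $b$ with the iterates $q^{a_0}$ and $q^{a_1}$, marking both bubbles at their common fixed point. This is possible because the image of the straightening map of a postcritically finite hyperbolic polynomial contains all hyperbolic maps with connected Julia sets [IK]. We obtain a hyperbolic polynomial $f=f_m$ of degree $k+1$, with connected Julia set, that has the following properties.

- The two fixed rays land at a common fixed point $p$. With $p$, they form a line $\Gamma$ bounding two open topological half-planes $\Pi_0,\Pi_1$.
- For $i=0,1$, there is a polynomial-like restriction of $f$ with filled Julia set $K_i\subset\Pi_i\cup\{p\}$. There is also a hybrid conjugacy $\psi_i:K(q)\to K_i$ from $q^{a_i}$ to $f$, with $\psi_i(\beta)=p$.

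Counting multiplicities shows that $K_0\cup K_1$ contains all finite critical points of $f$.

The basin of infinity is a John domain [CJY]. A connected, nondegenerate boundary of a planar John domain has conformal dimension one [Ki]. So $J(f_m)$ has conformal dimension one.

### The topology does not depend on $m$

The set $f^{-1}(\Gamma)$ consists of $k+1$ disjoint lines. Let $G_i$ be the complementary region containing the connected set $K_i\setminus f^{-1}(p)$. By Riemann–Hurwitz, $f:G_i\to\Pi_i$ has degree $2^{a_i}$. Hence $f^{-1}(K_i)\cap G_i\subset K_i$.

The lines bounding $G_0$ and $G_1$ account for all $k+1$ lines. Each remaining region is therefore a half-plane attached to some $K_i$ at a preimage of $p$, and it maps conformally onto $\Pi_{1-i}$.

Pull these half-planes back repeatedly under $f|_{G_i}$. We get disjoint half-planes in $\Pi_i$, one attached to $K_i$ at each point $\psi_i(y)$ with $y\in\mathcal B$. An iterate of $f$ maps each of them conformally onto $\Pi_{1-i}$. Let $Z_{iy}$ be the part of $K(f)$ in the closure of this half-plane, and let $Z_i=K(f)\cap\overline{\Pi_i}$.

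A univalent pullback of $Z_0$ or $Z_1$ under $f^n$ is cut off by two rays whose angles differ by at most $(k+1)^{-n}$. By local connectivity, only finitely many such pullbacks have diameter larger than any given positive number.

We claim that
$$Z_i=K_i\cup\bigcup_{y\in\mathcal B}Z_{iy}.\tag{7}$$
If the orbit of a bubble in $\Pi_i$ leaves $G_i$, then the bubble lies in some $Z_{iy}$. Otherwise its orbit reaches a periodic bubble in $K_i$, and so the bubble itself lies in $K_i$. The right side of (7) is closed and the bubbles are dense, so (7) follows.

Iterate (7). For each word $w=iy_1\cdots y_n$ we get a set $Z_w$ and an orientation-preserving copy $K_w=\psi_w(K(q))$, with
$$Z_w=K_w\cup\bigcup_{y\in\mathcal B}Z_{wy},\qquad Z_{wy}\cap K_w=\{\psi_w(y)\}=\{\psi_{wy}(\beta)\}.$$
Call these intersection points, and $p$, *junctions*. They are the iterated preimages of $p$. Each point of $K(f)$ lies in a copy $K_w$ or is the single point in an infinite nested sequence of sets $Z_w$.

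This description does not involve $m$. For a second polynomial $f_{m'}$, the maps $\psi'_w\circ\psi_w^{-1}$ extend to a bijection of filled Julia sets taking each $Z_w$ to $Z'_w$. It is a homeomorphism, because the diameters of these sets tend to zero.

The angles of the rays landing at junctions are dense. Their cyclic order is determined by the words and by the cyclic order of $\mathcal B\cup\{\beta\}$ around $K(q)$. So the homeomorphism of Julia sets is induced by a homeomorphism of the circle of external angles. It therefore extends radially over the basin of infinity.

### The quasisymmetric class determines $m$

Let $B_0,B_1,\dots$ be the chain of bubbles of $q$ along $[0,\beta)$, so that $q(B_{n+1})=B_n$. Put $C_n^i=\psi_i(\partial B_n)$. Then $f(C^i_{n+a_i})=C^i_n$. Let $\lambda=|f'(p)|>1$. Linearization at $p$ gives
$$|z-p|\asymp\lambda^{-n/a_i}\quad\text{for }z\in C_n^i.\tag{8}$$

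We need two topological facts, both of which follow from the description above.

First, the junctions are exactly the cut points of $J(f)$ that lie on no Jordan curve. Indeed, a point outside all the copies is not a cut point. Nor is a tip of a copy, unless it is a junction.

Second, any chain of distinct bubble boundaries that converges to $p$ eventually agrees with $(C_n^0)$ or $(C_n^1)$, up to a shift of the index. Such a chain stays in one copy, since no junction lies on a bubble. That copy contains $p$, so it is $K_0$ or $K_1$. In the tree of bubbles of $K(q)$, exactly one end converges to $\beta$.

Now let $\phi:J(f_m)\to J(f_{m'})$ be quasisymmetric. By the first fact, $\phi(p)$ is a junction. Compose $\phi$ with an iterate of $f_{m'}$, which is locally conformal on the Julia set. We obtain a quasisymmetric map defined near $p$ that takes $p$ to $p'$. By the second fact, it takes the two chains at $p$ to the two chains at $p'$, up to shifts.

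By (8), points of $C^0_{mn}$ and $C^1_n$ are at comparable distances from $p$. Their images must be at comparable distances from $p'$. Write $\lambda'$ for the modulus of the multiplier at $p'$.

If the two chains keep their labels, then $(\lambda')^{-mn/m'}\asymp(\lambda')^{-n}$ for all large $n$, so $m=m'$. If they are exchanged, then $(\lambda')^{-mn}\asymp(\lambda')^{-n/m'}$, so $m=m'=1$. ∎

## References

- **[BF]** J. Belk, B. Forrest, *Quasisymmetries of finitely ramified Julia sets*, Math. Ann. 393 (2025).
- **[BN]** J. Behrstock, W. Neumann, *Quasi-isometric classification of graph manifold groups*, Duke Math. J. 141 (2008).
- **[CJY]** L. Carleson, P. Jones, J.-C. Yoccoz, *Julia and John*, Bol. Soc. Brasil. Mat. 25 (1994).
- **[CM]** C. Cashen, A. Martin, *Quasi-isometries between groups with two-ended splittings*, Math. Proc. Cambridge Philos. Soc. 162 (2017).
- **[DH]** A. Douady, J. Hubbard, *Étude dynamique des polynômes complexes*, Publ. Math. Orsay (1984–85).
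- **[DT]** B. Duchesne, M. Tarocchi, *Homeomorphism types and groups of hyperbolic quadratic Julia sets*, arXiv:2612.13260.
- **[HK]** D. Herron, P. Koskela, *Mappings of finite distortion: gauge dimension of generalized quasicircles*, Illinois J. Math. 47 (2003).
- **[HL]** P. Haïssinsky, Y. Luo, *Quasisymmetric universality, quasi-isometric classification and topological rigidity of Kleinian groups*, arXiv:2608.12287.
- **[HP]** P. Haïssinsky, K. Pilgrim, *Quasisymmetrically inequivalent hyperbolic Julia sets*, Rev. Mat. Iberoam. 28 (2012).
- **[IK]** H. Inou, J. Kiwi, *Combinatorics and topology of straightening maps, I: compactness and bijectivity*, Adv. Math. 231 (2012).
- **[JS]** P. Jones, S. Smirnov, *Removability theorems for Sobolev functions and quasiconformal maps*, Ark. Mat. 38 (2000).
- **[Ki]** K. Kinneberg, *Conformal dimension and boundaries of planar domains*, Trans. Amer. Math. Soc. 369 (2017).
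- **[LMM]** Y. Luo, M. Mj, S. Mukherjee, *Universality of the Basilica*, arXiv:2601.13553.
- **[LN]** Y. Luo, D. Ntalampekos, *Uniformization of Julia sets of geometrically finite rational maps*, arXiv:2610.21945.
- **[Mc]** C. McMullen, *The question mark function, welding, and complex dynamics*, Invent. Math. (2026).
- **[Mi]** J. Milnor, *Dynamics in One Complex Variable*, 3rd ed., Princeton University Press, 2006.
- **[TY]** Tan Lei, Y. Yin, *Local connectivity of the Julia set for geometrically finite rational maps*, Sci. China Ser. A 39 (1996).
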